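\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\reg}{reg}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title[Dimension of hyperbolic Coxeter groups]{A doubly logarithmic bound for the dimension of hyperbolic Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a word-hyperbolic Coxeter group with $n$ generators and arbitrary labels, we show that its virtual cohomological dimension is at most $90\log\log n+C$, where $C$ is an absolute constant. The number of generators can be replaced by the chromatic number of the Coxeter diagram. The same bound holds for the regularity of the Stanley--Reisner ring of the nerve over every field.
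\end{abstract}

\maketitle

\section{Introduction}

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\Gamma$ be a torsion-free subgroup of finite index in $W$. The \emph{virtual cohomological dimension} of $W$ is the number
\begin{equation*}
\vcd W=\max\{\,j \mid H^j(\Gamma;M)\neq 0 \text{ for some } \mathbb{Z}\Gamma\text{-module } M\,\},
\end{equation*}
which does not depend on $\Gamma$. We call $(W,S)$ \emph{hyperbolic} if $W$ is word-hyperbolic. When $W$ is hyperbolic and infinite, its Gromov boundary has dimension $\vcd W-1$ \cite{BM}.

How large the dimension of a hyperbolic Coxeter group can be is an old question. Vinberg \cite{V} showed that there are no cocompact reflection groups in $\mathbb{H}^d$ for $d\geq 30$. Moussong \cite{M} conjectured that $\vcd W$ is bounded over all hyperbolic Coxeter groups, and Gromov and Bestvina raised the same question (see \cite{JS}). Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} proved the bound $61$ for virtual Poincar\'e duality groups, but disproved the conjecture in general. Osajda \cite{O} later gave a simpler construction. These examples use enormous generating sets, so one is led to ask how fast the dimension can grow with the number of generators.

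For \emph{right-angled} groups, Constantinescu, Kahle and Varbaro deduced the following from a theorem of Dao, Huneke and Schweig on edge ideals.

\begin{theorem}[\cite{DHS,CKV}]\label{t:old}
If $(W,S)$ is a right-angled hyperbolic Coxeter system with $|S|=n$, then
\begin{equation*}
\vcd W\leq \log_{5/2} n+2.
\end{equation*}
\end{theorem}

They also obtained a doubly logarithmic bound, again in the right-angled case, when the nerve is Cohen--Macaulay or has nonzero homology in its top dimension \cite[Section 4]{CKV}. Both arguments use the fact that the nerve is a flag complex without induced squares. For a general Coxeter system the nerve need not be flag and may contain induced squares, and we know of no published bound that is sublinear in $n$. Our main result is a doubly logarithmic bound with no hypothesis on the labels or on the nerve. Unless a base is shown, logarithms are natural.

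\begin{theorem}\label{t:rank}
There is an absolute constant $C$ such that every hyperbolic Coxeter system $(W,S)$ with $|S|=n\geq 3$ satisfies
\begin{equation*}
\vcd W\leq 90\log\log n+C.
\end{equation*}
\end{theorem}

Thus a hyperbolic Coxeter group of dimension $d$ needs a number of Coxeter generators that is doubly exponential in $d$. The proof gives more. Recall that the \emph{diagram} of $(W,S)$ is the graph on $S$ whose edges are the pairs of non-commuting generators.

\begin{theorem}\label{t:chrom}
There is an absolute constant $C$ such that, if $(W,S)$ is hyperbolic and its diagram can be properly colored with $k\geq 3$ colors, then
\begin{equation*}
\vcd W\leq 90\log\log k+C.
\end{equation*}
\end{theorem}

In particular, Moussong's conjecture is true for every class of diagrams of bounded chromatic number, such as planar diagrams or diagrams of bounded degree. There is also a version for Stanley--Reisner rings; the nerve is defined in Section 2.

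\begin{theorem}\label{t:reg}
Let $(W,S)$ and $k$ be as in Theorem \ref{t:chrom}, let $L$ be the nerve of $(W,S)$, and let $\F$ be any field. Then the Castelnuovo--Mumford regularity of the Stanley--Reisner ring $\F[L]$ satisfies
\begin{equation*}
\reg \F[L]\leq 90\log\log k+C,
\end{equation*}
where $C$ is an absolute constant.
\end{theorem}

Section 2 collects the facts about diagrams and nerves that we need. In Section 3 we prove the three theorems, assuming one lemma whose proof occupies Section 4. In Section 5 we discuss the hypotheses, and the question of sharpness, which we do not settle.

\section{Some Background}

From now until the end of Section 4 we fix a hyperbolic Coxeter system $(W,S)$ and a field $\F$.

\subsection{Coxeter Diagrams}
Two generators are \emph{joined} if they are adjacent in the diagram, that is, if their product has order at least $3$ (possibly infinite). For $A\subseteq S$ put
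\begin{equation*}
A^\perp=\{\,s\in S\setminus A \mid s \text{ is joined to no element of } A\,\},
\end{equation*}
and write $a^\perp$ for $\{a\}^\perp$. A subset of $S$ is \emph{commuting} if no two of its elements are joined. For $V\subseteq S$, let $\chi(V)$ be the least number of commuting sets that cover $V$. This is the chromatic number of the diagram restricted to $V$. It is monotone and subadditive in $V$, and $\chi(V)\leq |V|$.

A subset of $S$ is \emph{spherical} if it generates a finite group. By Moussong's criterion (\cite{M}, \cite[Section 12.6]{D}), a Coxeter system is hyperbolic if and only if it has no irreducible affine subsystem of rank at least $3$, and $A^\perp$ is spherical for every non-spherical $A$. We will use only the following three properties.

\begin{lemma}\label{l:facts}
\emph{(a)} The diagram of a spherical set $A$ is a forest in which every degree is at most $3$. In particular $\chi(A)\leq 2$. Three pairwise joined generators form a non-spherical set, and so does a generator together with four generators joined to it.

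\emph{(b)} A minimal non-spherical set has between $2$ and $5$ elements, and its diagram is connected.

\emph{(c)} If $A$ is not spherical, then $A^\perp$ is spherical.
\end{lemma}

\begin{proof}
Part (a) is read off from the classification of finite Coxeter groups, and (c) is part of Moussong's criterion. By Lann\'er's classification (\cite{La}, \cite[Section 6.9]{D}), a minimal non-spherical set has a connected diagram, and it is either affine or has at most $5$ elements. In a hyperbolic system an irreducible affine subsystem has exactly $2$ elements. This gives (b).
\end{proof}

The next lemma is an analogue of Wagon's bound \cite{W} for graphs with no induced pair of disjoint edges, and its proof adapts his argument.

\begin{lemma}\label{l:wagon}
Let $V\subseteq S$ be nonempty, and let $\omega$ be the largest size of a set of pairwise joined elements of $V$. Then $\chi(V)\leq 8\omega^3$.
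\end{lemma}

\begin{proof}
We first show that $\chi(Y)\leq 7$ whenever the diagram of $Y\subseteq S$ has no triangle. This is clear if $Y$ is spherical. Otherwise let $T\subseteq Y$ be a minimal non-spherical set. Every element of $T$ is joined to another element of $T$, so $Y$ is covered by $T^\perp$ and the sets $\{y\in Y\mid y \text{ is joined to } s\}$ with $s\in T$. There are at most five of the latter sets, and each is commuting because there is no triangle. Since $\chi(T^\perp)\leq 2$, we get $\chi(Y)\leq 7$.

Now let $I\subseteq V$ consist of $\omega$ pairwise joined elements. For $v\in V\setminus I$, the set $J(v)=I\cap v^\perp$ is nonempty by the maximality of $\omega$. If $|J(v)|\geq 3$, then $v\in A^\perp$ for a three-element set $A\subseteq I$, and $A^\perp$ is spherical. If $J\subseteq I$ has one or two elements, then $\{v\in V\setminus I\mid J(v)=J\}$ contains no triangle, since replacing $J$ by such a triangle would enlarge $I$. Therefore
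\begin{equation*}
\chi(V)\leq \omega+2\binom{\omega}{3}+7\left(\omega+\binom{\omega}{2}\right)\leq 8\omega^3. \qedhere
\end{equation*}
\end{proof}

\subsection{Nerves and Their Links}
The \emph{nerve} $L$ is the simplicial complex of spherical subsets of $S$. For a spherical set $\tau$ and a set $U\subseteq S\setminus\tau$, consider the complex
\begin{equation*}
L(\tau,U)=\{\,\sigma\subseteq U\mid \tau\cup\sigma \text{ is spherical}\,\},
\end{equation*}
which is the link of $\tau$ restricted to $U$. Its Leray number is
\begin{equation*}
\lambda(\tau,U)=\max\{\,j\mid \widetilde H_{j-1}(L(\tau,U');\F)\neq 0 \text{ for some } U'\subseteq U\,\}.
\end{equation*}
Here $\widetilde H_{-1}(\{\emptyset\};\F)=\F$, so $\lambda(\tau,U)\geq 0$. If $\tau\cup U$ is spherical, then $\lambda(\tau,U)=0$.

When $L$ is not flag, a link need not be an induced subcomplex of $L$. For this reason we work with all links at once, and define for $V\subseteq S$
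\begin{equation*}
\Lambda(V)=\max\{\,\lambda(\tau,U)\mid U\subseteq V,\ \tau\subseteq S\setminus U \text{ spherical}\,\}.
\end{equation*}
This quantity is monotone in $V$.

\begin{lemma}\label{l:vcd}
We have $\reg\F[L]\leq\Lambda(S)$ for every field $\F$, and $\vcd W\leq \Lambda(S)$ for a suitable field $\F$.
\end{lemma}

\begin{proof}
Hochster's formula \cite[Corollary 5.12]{MS} gives $\reg\F[L]=\lambda(\emptyset,S)$. By \cite[Corollary 8.5.5]{D}, in the form recorded in \cite[Section 2]{CKV},
\begin{equation}\label{e:davis}
\vcd W=\max\{\,j\mid \widetilde H^{j-1}(L(\emptyset,S\setminus\sigma);\mathbb{Z})\neq 0 \text{ for some spherical } \sigma\,\}.
\end{equation}
If a finite complex has nonzero reduced integral cohomology in some degree, then by universal coefficients it has nonzero reduced homology in that degree over some prime field. For that field $\vcd W\leq\lambda(\emptyset,S)$.
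\end{proof}

\subsection{Cores}
The case $|B|=1$ of the following lemma is the usual inequality between a complex, a deletion and a link; compare \cite[Section 2]{DHS}.

\begin{lemma}\label{l:link}
Let $\tau$ be spherical and let $B\subseteq U\subseteq S\setminus\tau$. Then there is a set $\beta\subseteq B$ such that $\tau\cup\beta$ is spherical and
\begin{equation*}
\lambda(\tau,U)\leq|\beta|+\lambda(\tau\cup\beta,U\setminus B).
\end{equation*}
\end{lemma}

\begin{proof}
By induction on $|B|$ it is enough to treat $B=\{a\}$. If $\tau\cup\{a\}$ is not spherical, then $a$ is not a vertex of $L(\tau,U)$, and we take $\beta=\emptyset$. Otherwise let $a\in U'\subseteq U$ and put $U''=U'\setminus\{a\}$. The complex $L(\tau,U')$ is obtained from $L(\tau,U'')$ by attaching a cone over $L(\tau\cup\{a\},U'')$. Hence the sequence
\begin{equation*}
\widetilde H_{j-1}(L(\tau,U''))\longrightarrow \widetilde H_{j-1}(L(\tau,U'))\longrightarrow \widetilde H_{j-2}(L(\tau\cup\{a\},U''))
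\end{equation*}
is exact. So one of $\beta=\emptyset$ and $\beta=\{a\}$ works.
\end{proof}

For an integer $r\geq 1$, we call a set $U\subseteq S$ an \emph{$r$-core} if
\begin{equation*}
\Lambda(U)\geq r\qquad\text{and}\qquad \Lambda(U\cap a^\perp)\geq r-4\quad\text{for every } a\in U.
\end{equation*}
Cores take the place of the trimmed graphs of \cite[Section 4]{DHS}.

\begin{corollary}\label{c:core}
If $\Lambda(V)\geq r\geq 1$, then $V$ contains an $r$-core.
\end{corollary}

\begin{proof}
Choose $\tau$ and $U\subseteq V$ with $\lambda(\tau,U)\geq r$, where $U$ is minimal for this $\tau$. Let $a\in U$. By minimality and Lemma \ref{l:link}, the set $\tau\cup\{a\}$ is spherical and $\lambda(\tau\cup\{a\},U\setminus\{a\})\geq r-1$. Apply Lemma \ref{l:link} to this pair, taking for $B$ the set of elements of $U$ joined to $a$. Since $\{a\}\cup\beta$ is spherical, Lemma \ref{l:facts}(a) gives $|\beta|\leq 3$. Thus $\lambda(\tau\cup\{a\}\cup\beta,U\cap a^\perp)\geq r-4$.
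\end{proof}

\section{Proof of Theorems \ref{t:rank}, \ref{t:chrom} and \ref{t:reg}}

The plan is as follows. Inside a core we may pass to the generators that commute with any element we like, and $\Lambda$ drops by at most $4$. A counting argument shows that three well chosen steps of this kind reduce the chromatic number from $k$ to a fixed power of $k$ less than one. The generators that spoil the count lie in a small number of spherical sets, so they can be set aside. After about $\log\log k$ rounds the chromatic number is bounded, and at that point the following lemma applies.

\begin{lemma}\label{l:base}
If $V\subseteq S$ and $\chi(V)\leq k$, where $k\geq 1$ is an integer, then
\begin{equation*}
\Lambda(V)\leq 4k^2+5(3k+1)^5.
\end{equation*}
\end{lemma}

We postpone its proof to Section 4 and turn to the counting argument.

\begin{lemma}\label{l:step}
There is an absolute constant $t_0$ with the following property. Let $r\geq 1$ be an integer and let $t\geq t_0$ be real. Suppose that $\chi(U)\geq t$ for every $U\subseteq S$ with $\Lambda(U)\geq r$. Then $\chi(V)> t^{8/7}$ for every $V\subseteq S$ with $\Lambda(V)\geq r+12$.
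\end{lemma}

\begin{proof}
Put $p=\lfloor t^{1/3}/2\rfloor$ and $q=\lceil 200\,t^{1/7}\rceil$. Since $1/3>2/7$ and $4/7<1$, we can choose $t_0$ so that
\begin{equation}\label{e:param}
p\geq 6q\,t^{1/7}\qquad\text{and}\qquad q^4\leq t
\end{equation}
for all $t\geq t_0$.

By the hypothesis and Lemma \ref{l:wagon}, every set $U$ with $\Lambda(U)\geq r$ contains a set $I$ of $p$ pairwise joined generators. For such a set $I$, let $E(I)$ be the union of the sets $A^\perp$ over the three-element subsets $A\subseteq I$. Each $A^\perp$ is spherical, so
\begin{equation}\label{e:exc}
\chi(E(I))\leq 2\binom p3\leq\frac{t}{24}.
\end{equation}
A generator outside $E(I)$ belongs to $a^\perp$ for at most two elements $a\in I$.

Suppose now, for a contradiction, that $\Lambda(V)\geq r+12$ and $k=\chi(V)\leq t^{8/7}$. Fix a partition of $V$ into $k$ commuting sets, which we call \emph{classes}.

\begin{claim}\label{c:rows}
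There are generators $a_1,\dots,a_q$, distinct generators $w_1,\dots,w_q$ belonging to a single class, and subsets $Y_1,\dots,Y_q$ of $V$ such that

\emph{(i)} $w_i$ is joined to $a_j$ whenever $i\neq j$;

\emph{(ii)} $Y_j\subseteq a_j^\perp\cap w_j^\perp$ and $\Lambda(Y_j)\geq r+4$ for every $j$.
\end{claim}

\begin{proof}
Take an $(r+12)$-core $U\subseteq V$ and a set $I=\{a_1,\dots,a_p\}\subseteq U$ of pairwise joined generators. For each $i$, take an $(r+8)$-core $U_i\subseteq U\cap a_i^\perp$. Then $\chi(U_i)\geq t$, so by \eqref{e:exc} the set $U_i\setminus E(I)$ meets at least $t/2$ classes. By \eqref{e:param} we have $pt/(2k)\geq 3q$. Hence some class $P$ meets $U_i\setminus E(I)$ for at least $3q$ indices $i$. For each of these indices choose $w_i\in (P\cap U_i)\setminus E(I)$.

Since $w_i\in a_i^\perp$, we have $w_i\notin I$. Since also $w_i\notin E(I)$, there is at most one $j\neq i$ such that $w_i$ is not joined to $a_j$. On our set of indices, draw an arrow from $i$ to $j$ in this situation. Every set of $m$ indices spans at most $m$ arrows, so every nonempty subgraph has a vertex of degree at most $2$, and the underlying graph is $3$-colorable. Thus there are $q$ indices with no arrow among them, and we renumber them $1,\dots,q$. This gives (i). The generators $w_1,\dots,w_q$ are distinct, because $w_j$ is the only one that is not joined to $a_j$. Finally, $Y_j=U_j\cap w_j^\perp$ satisfies (ii), because $U_j$ is an $(r+8)$-core containing $w_j$.
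\end{proof}

\begin{claim}\label{c:fat}
For some $j$ we can write $Y_j=Y'\cup Y''$ with $\chi(Y')\leq t/4$ and $|Y''|\leq 3k$.
\end{claim}

\begin{proof}
For each $j$, let $F_j$ be the union of the sets $A^\perp$, where $A$ consists of $a_j$ and four of the generators $w_i$ with $i\neq j$. By (i) each such $A$ is non-spherical. Therefore
\begin{equation*}
\chi(F_j)\leq 2\binom q4\leq\frac{t}{12}.
\end{equation*}
Let $x\in Y_j\setminus F_j$. As $x\in a_j^\perp$, it is different from every $w_i$ with $i\neq j$. As $x\notin F_j$, it is joined to all but at most three of them.

Call a class $Q$ \emph{large for $j$} if $Q$ contains at least four elements of $Y_j\setminus F_j$. We show that a class is large for at most $25$ indices. Suppose that $Q$ is large for $m>25$ indices. For each such index $j$ choose a four-element set $X_j\subseteq (Q\cap Y_j)\setminus F_j$. Among these indices, draw an arrow from $j$ to $i\neq j$ if some element of $X_j$ is not joined to $w_i$. There are at most $12m<\binom m2$ arrows, so there are two indices $i\neq j$ with no arrow in either direction. Then
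\begin{equation*}
A=\{w_i\}\cup X_j\qquad\text{and}\qquad A'=\{w_j\}\cup X_i
\end{equation*}
are both non-spherical, by Lemma \ref{l:facts}(a). The generators $w_i$ and $w_j$ are distinct and lie in one class. By (ii) we have $X_i\subseteq w_i^\perp$ and $X_j\subseteq w_j^\perp$. The sets $X_i$ and $X_j$ lie in the class $Q$, and they are disjoint because $w_i$ is joined to every element of $X_j$ and to no element of $X_i$. Hence $A'\subseteq A^\perp$, contrary to Lemma \ref{l:facts}(c).

It follows that for some $j$ at most $25k/q\leq t/8$ classes are large. Let $Y'$ be the set of elements of $Y_j$ that lie in $F_j$ or in one of these classes. Then $\chi(Y')\leq t/12+t/8\leq t/4$. The set $Y''=Y_j\setminus Y'$ has at most three elements in each class.
\end{proof}

To finish the proof of the lemma, take an $(r+4)$-core $U'\subseteq Y_j$, with $j$ as in Claim \ref{c:fat}, and a set $I'\subseteq U'$ of $p$ pairwise joined generators. Each element of $Y''\setminus E(I')$ lies in $b^\perp$ for at most two $b\in I'$. So there is a $b\in I'$ with
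\begin{equation*}
|(Y''\setminus E(I'))\cap b^\perp|\leq\frac{6k}{p}\leq\frac t2,
\end{equation*}
where we used \eqref{e:param}. The set $U'\cap b^\perp$ satisfies $\Lambda(U'\cap b^\perp)\geq r$. On the other hand, it is covered by $Y'$, by $E(I')$ and by at most $t/2$ further generators. Thus
\begin{equation*}
\chi(U'\cap b^\perp)\leq\frac t4+\frac{t}{24}+\frac t2<t,
\end{equation*}
which contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:rank}, \ref{t:chrom} and \ref{t:reg}]
We may assume that $t_0$ is an integer and that $t_0\geq 3$. Put
\begin{equation*}
r_0=4t_0^2+5(3t_0+1)^5+1.
\end{equation*}
By Lemma \ref{l:base}, $\Lambda(V)\geq r_0$ implies $\chi(V)\geq t_0$. By Lemma \ref{l:step} and induction on $m\geq 0$,
\begin{equation}\label{e:iter}
\Lambda(V)\geq r_0+12m\quad\Longrightarrow\quad\chi(V)\geq t_0^{(8/7)^m}.
\end{equation}
Let $k\geq 3$ satisfy $\chi(S)\leq k$. If $\Lambda(S)\geq r_0$, apply \eqref{e:iter} with $V=S$ and $m=\lfloor(\Lambda(S)-r_0)/12\rfloor$. Since $\log t_0\geq 1$, this gives $m\log(8/7)\leq\log\log k$. As $12/\log(8/7)<90$, we obtain
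\begin{equation*}
\Lambda(S)\leq 90\log\log k+r_0+12.
\end{equation*}
The same inequality is trivial if $\Lambda(S)<r_0$. The constant $C=r_0+12$ depends neither on $(W,S)$ nor on $\F$. Theorems \ref{t:chrom} and \ref{t:reg} now follow from Lemma \ref{l:vcd}, and Theorem \ref{t:rank} is the case $k=n$.
\end{proof}

\section{Proof of Lemma \ref{l:base}}

We first pass from bounded chromatic number to bounded degree, and then treat diagrams of bounded degree. Partition $V$ into commuting sets $P_1,\dots,P_k$, some of which may be empty.

\begin{claim}\label{c:sparse}
Let $Y\subseteq V$ satisfy $\Lambda(Y)\geq 1$, and let $i\neq j$. Then there is a set $Y'\subseteq Y$ with $\Lambda(Y')\geq\Lambda(Y)-4$ such that each element of $Y'\cap P_i$ is joined to at most three elements of $Y'\cap P_j$.
\end{claim}

\begin{proof}
Let $U\subseteq Y$ be a $\Lambda(Y)$-core. If $U\cap P_i$ is empty, take $Y'=U$. Otherwise choose $a\in U\cap P_i$ joined to as many elements of $U\cap P_j$ as possible, and put $Y'=U\cap a^\perp$. Then $\Lambda(Y')\geq\Lambda(Y)-4$.

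Suppose that some $w\in Y'\cap P_i$ is joined to every element of a four-element set $X\subseteq Y'\cap P_j$. No element of $X$ is joined to $a$. By the choice of $a$, there is then a four-element set $X'\subseteq U\cap P_j$ whose elements are joined to $a$ but not to $w$. The sets $\{w\}\cup X$ and $\{a\}\cup X'$ are disjoint and non-spherical. Since $P_i$ and $P_j$ are commuting, no edge runs between them. This contradicts Lemma \ref{l:facts}(c).
\end{proof}

The second step rests on the fact that any two minimal non-spherical sets meet or are joined by an edge. This fact is also central to the dimension bounds in \cite{V} and \cite{JS}.

\begin{claim}\label{c:degree}
Suppose that each element of $Y\subseteq S$ is joined to at most $\Delta$ elements of $Y$. Then $\Lambda(Y)\leq 5(\Delta+4)^5$.
\end{claim}

\begin{proof}
Choose $\tau_0$ and $U_0\subseteq Y$ with $\lambda(\tau_0,U_0)=\Lambda(Y)$. After discarding the elements of $U_0$ that are not vertices of $L(\tau_0,U_0)$, we may assume that $\tau_0\cup\{u\}$ is spherical for all $u\in U_0$. If $\tau_0\cup U_0$ is spherical, then $\Lambda(Y)=0$. Otherwise let $T\subseteq\tau_0\cup U_0$ be a minimal non-spherical set, and put $Z_0=T$.

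For $i=0,\dots,4$ we construct $(\tau_{i+1},U_{i+1},Z_{i+1})$ from $(\tau_i,U_i,Z_i)$. Let $B_i$ be the set of elements of $U_i$ that lie in $Z_i$ or are joined to an element of $Z_i$. Let $\beta_i\subseteq B_i$ be given by Lemma \ref{l:link} for the pair $(\tau_i,U_i)$, and set
\begin{gather*}
\tau_{i+1}=\tau_i\cup\beta_i,\qquad U_{i+1}=U_i\setminus B_i,\\
Z_{i+1}=Z_i\cup\{\,s\in\tau_{i+1}\mid s\text{ is joined to an element of }Z_i\,\}.
\end{gather*}
The sets $\tau_i$ are spherical and increase with $i$, while the sets $\tau_i\cup U_i$ decrease. Also $Z_i\subseteq T\cup\tau_i$. The sets $\beta_i$ are pairwise disjoint and $\beta_i\subseteq Z_{i+1}$, so
\begin{equation}\label{e:five}
\Lambda(Y)\leq|Z_5|+\lambda(\tau_5,U_5).
\end{equation}

We next bound $|Z_5|$. Let $z\in Z_i$. If $z\in\tau_{i+1}$, then $z$ is joined to at most three elements of $\tau_{i+1}$. If not, then $z\in T\setminus\tau_0\subseteq U_0$. In that case $z$ is joined to at most three elements of $\tau_0$, since $\tau_0\cup\{z\}$ is spherical, and to at most $\Delta$ elements of $\tau_{i+1}\setminus\tau_0\subseteq Y$. Hence $|Z_{i+1}|\leq(\Delta+4)|Z_i|$, and therefore $|Z_5|\leq 5(\Delta+4)^5$.

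By \eqref{e:five} it remains to show that $\tau_5\cup U_5$ is spherical. If it is not, let $T'\subseteq\tau_5\cup U_5$ be a minimal non-spherical set. By Lemma \ref{l:facts}(c), some $u_1\in T'$ is not in $T^\perp$. Since every element of $T$ is joined to another element of $T$, this $u_1$ is joined to some $u_0\in T=Z_0$. The set $T'$ meets $U_5$, because $\tau_5$ is spherical. By Lemma \ref{l:facts}(b), its diagram contains a path $u_1,\dots,u_m$ with $m\leq 5$ and $u_m\in U_5$.

We check by induction that $u_i\in\tau_i\cap Z_i$ for $1\leq i\leq m$. The generator $u_i$ is joined to $u_{i-1}\in Z_{i-1}$, so $u_i\notin U_i$. Since $u_i\in\tau_5\cup U_5\subseteq\tau_i\cup U_i$, we get $u_i\in\tau_i$, and then $u_i\in Z_i$ by the definition of $Z_i$. In particular $u_m\in\tau_5$. This is impossible, as $\tau_5$ and $U_5$ are disjoint.
\end{proof}

To prove Lemma \ref{l:base} we may assume that $\Lambda(V)>4k^2$. Apply Claim \ref{c:sparse} successively to the $k(k-1)$ ordered pairs $(i,j)$. The degree bound obtained for one pair persists on passing to a subset. We therefore end with a set $Y\subseteq V$ such that $\Lambda(Y)\geq\Lambda(V)-4k^2$ and each element of $Y$ is joined to at most $3(k-1)$ elements of $Y$. Claim \ref{c:degree} gives $\Lambda(Y)\leq 5(3k+1)^5$, and the lemma follows. \qed

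\section{Final Comments}

(1) Theorem \ref{t:rank} cannot be reduced to the right-angled case by passing to special subgroups. There are hyperbolic Coxeter systems of arbitrarily large dimension in which every right-angled special subgroup is finite.

To see this, note that by \cite{JS} and \eqref{e:davis} there are, for arbitrarily large $d\geq 2$, finite flag complexes $X$ without induced squares such that $H^d(X;\mathbb{Z})\neq 0$. Take the vertices of $X$ as generators, with label $2$ on the edges of $X$ and label $7$ on all other pairs. There is no affine subsystem. Two disjoint non-spherical sets with no edge of the diagram between them would give an induced square in $X$. So the resulting group $W$ is hyperbolic by Moussong's criterion.

A face of the nerve $L$ that is not in $X$ consists of a non-edge $\{a,a'\}$ of $X$ together with a set of common neighbors of $a$ and $a'$ in $X$. These common neighbors span a simplex, possibly empty. Thus the chain complex of $(L,X)$ is a direct sum, over the non-edges, of complexes that are either acyclic or concentrated in degree $1$. It follows that $H^d(L;\mathbb{Z})\cong H^d(X;\mathbb{Z})$, and $\vcd W\geq d+1$ by \eqref{e:davis}.

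\medskip

(2) Both conditions in Moussong's criterion are needed. The affine system $\widetilde A_{n-1}$ satisfies Lemma \ref{l:facts}(c), and it has $n$ generators, a $3$-colorable diagram and dimension $n-1$. A product of $m$ infinite dihedral groups satisfies Lemma \ref{l:facts}(b), and it has $2m$ generators, a $2$-colorable diagram and dimension $m$.

\medskip

(3) We have not tried to optimize the coefficient $90$, and the constant $C$ given by the proof is very large. More importantly, we do not prove that the order $\log\log n$ is attained. The constructions in \cite{JS,O} show that no constant bound holds, but the estimate in \cite{CKV} for the number of generators that suffice to reach dimension $d$ is far larger than doubly exponential in $d$. Sharpness of Theorem \ref{t:rank} amounts to the existence of hyperbolic Coxeter groups of dimension at least $d$ with $2^{2^{O(d)}}$ generators.

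\end{document}
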